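\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\Sh}{{\mathbb S}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\hb}{\hbar}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\rad}{\mathrm{rad}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\begin{document}
\title[Genus one quantum hyperplane section theorem]
{Genus One Quantum Hyperplane Section Theorem For Vector Bundles On
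Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We extend Kim's quantum hyperplane section theorem to elliptic curves on
Calabi--Yau zero loci of globally generated vector bundles over homogeneous
spaces. The bundle need not be decomposable or ample. After the mirror
transformation, the genus one potential is an explicit combination of
logarithms of genus zero determinants, plus a term which vanishes for ample
bundles. The proof compares the zero locus with the projectivization of the
bundle.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}

The quantum hyperplane section theorem of Kim \cite{Kim} counts rational
curves on a nonnegative complete intersection $Y$ in a homogeneous space
$X=G/P$. One multiplies the coefficients of the $J$-function of $X$ by
hypergeometric factors, and a change of variables, the mirror transformation,
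turns the result into the $J$-function of $Y$. Lee \cite{Lee} and Coates and
Givental \cite{CG} extended this to all projective manifolds $X$.

In genus one the virtual class of $Y$ is no longer an Euler class on the
space of maps to $X$. For Calabi--Yau manifolds, Bershadsky, Cecotti, Ooguri
and Vafa \cite{BCOV} nevertheless predicted a closed formula involving the
same mirror transformation. It was proved by Zinger \cite{Z1,Z2} for
hypersurfaces, and by Popa \cite{Po} for complete intersections, in projective
space. A second approach, through quasimaps \cite{KL,CK} (see also
\cite{GZZ}), depends on a presentation of $X$ as a GIT quotient. For general
$X$ there are an algorithm for hypersurfaces \cite{FL} and the logarithmic
gauged linear sigma model \cite{CJR}. In this paper we prove a genus one
formula for all homogeneous spaces and for zero loci of globally generated
bundles, with no assumption on how the bundle decomposes.

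\bigskip

Let $X$ be a projective manifold of dimension $n$, let $V$ be a globally
generated bundle of rank $l$, and let $Y$ be the zero locus of a transverse
section $\sigma$. Put $m=n-l$ and $E=V^\vee$. Let $P=\PP(E)$ be the bundle of
lines in $E$, and $\xi=c_1(\cO_P(1))$. As a section of $\cO_P(1)$, $\sigma$
defines a smooth divisor $D\subset P$.

Suppose that $c_1(V)=c_1(X)$ and $l\ge2$. Then $c_1(P)=l\xi$. To a curve in
$P$ of degree $k$ with respect to $\xi$, lying over $\beta\in H_2(X)$, we
attach the monomial
\begin{equation}\label{sign}
\bar q^{\,\beta}s^k,\qquad \bar q^{\,\beta}:=(-1)^{\langle c_1(V),\beta\rangle}q^\beta ,
\qquad \deg q=0,\quad \deg s=l .
\end{equation}
We need three kinds of genus zero data. All determinants below are power
series in $q$, normalized to be $1$ at $q=0$.

\smallskip
{\it The mirror transformation.} Write
$e_x(A)=\sum_i x^{\mathrm{rk}A-i}c_i(A)$. Pushing forward from the spaces
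$\Mb_{0,1}(X,\beta)$ of maps $f:(C,x_0)\to X$, define
\[
I=1+\sum_{\beta\ne0}q^\beta\,\ev_*
\frac{e_\hb\bigl(H^1(C,f^*E(-x_0))^\vee\bigr)}{\hb(\hb-\psi)}
=I_0\Bigl(1+\frac{\gamma}{\hb}+O(\hb^{-2})\Bigr).
\]
Here $I_0$ is a scalar series and $\gamma$ takes values in $H^2(X)$.

{\it The discriminants.} Let $\Delta_k$ be the determinant of the small
quantum multiplication by $\xi$, from degree $k$ to degree $k+1$ of
$H^*(P)[s^{\pm1}]$. It depends only on $k$ modulo $l$.

{\it The period determinants.} Iritani and Koto \cite{IK} identify the small
quantum cohomology $H^*(P)[s]$ of $P$ with the equivariant quantum cohomology
$H^*(X)[\mu]$ of the total space of $E$ (see \ref{fourier}). Let $w_k$ be the
determinant of this map $H^*(P)[s]\to H^*(X)[\mu]$ in degree $k$.

\smallskip
Let $N_\beta$ be the unmarked genus one invariant of $Y$, summed over the
classes which map to $\beta$. Let $F^P$ and $F^D$ be the generating series, in
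$\bar q$, of the unmarked genus one invariants of $P$ and $D$ in nonzero
classes of $\xi$-degree $0$. Let $B(x)$ be the function of period $1$ which
equals $x^2-x+\frac16$ on $[0,1]$, and put
\[
c=\frac{n+l-1}2,\qquad
\kappa_k=\frac l4\,B\Bigl(\frac{k+1-m/2}{l}\Bigr)-\frac{m}{48\,l}.
\]

\begin{theorem}\label{main}
Let $X$ be a homogeneous space, or more generally a projective manifold with
no odd cohomology and with generically semisimple big quantum cohomology. Let
$V$ be globally generated of rank $l\ge2$, with $c_1(V)=c_1(X)$. Then
\begin{align*}
\sum_{\beta\neq0}N_\beta\,q^\beta e^{\langle\gamma,\beta\rangle}
={}&\frac1{24}\int_Yc_{m-1}(Y)\,\gamma+\frac{\chi(Y)}{24}\log I_0
-\sideset{}{'}\sum_{k\le c}\log w_k\\
&+\sum_{k=0}^{l-1}\kappa_k\log\Delta_k+F^D-\frac{l-1}{l}F^P ,
\end{align*}
where the prime means that a term with $k=c$ has weight $\frac12$.
\end{theorem}

\begin{corollary}
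{\rm 1)} If $V$ is ample, then $F^P=F^D=0$ and the $\Delta_k$ are polynomials.

{\rm 2)} Write $\gamma=\sum\gamma_ip_i$ in a basis of $H^2(X)$, with
corresponding variables $q_i$. If $m=3$, then
\[
\sideset{}{'}\sum_{k\le c}\log w_k=\frac{b_2(X)+3}2\log I_0+
\frac12\log\det\Bigl(\delta_{ij}+q_j\frac{\partial\gamma_i}{\partial q_j}\Bigr).
\]

{\rm 3)} If $V=\bigoplus L_j$ with all $L_j$ ample, then $I$ is Kim's series
\[
I=\sum_\beta q^\beta J^X_\beta\prod_j\prod_{i=1}^{\langle L_j,\beta\rangle}(L_j+i\hb),
\]
where $\sum q^\beta J^X_\beta$ is the small $J$-function of $X$. All the
$\Delta_k$ are then equal, and $\sum\kappa_k$ is $-\frac{m+1}{48}$ for odd $m$
and $-\frac{m-2}{48}$ for even $m$.
\end{corollary}

The geometric half of the proof needs neither semisimplicity nor a condition
on $c_1(V)$. Denote by $\cF$ the genus one descendant potentials, and by
$J^V_\tau$ and $\cF^V$ the $J$-function and the potential of $X$ twisted by
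$e_\lambda(V)$ (see \ref{twisted}).

\begin{theorem}\label{general}
Let $V$ be a globally generated bundle on any projective manifold $X$. For a
formal parameter $\tau\in H^{\mathrm{even}}(X)[\lambda]$, let $\bt(-\hb)$ be the
polynomial part in $\hb$ of $\hb\,(J^V_\tau|_{\lambda=-\xi-\hb}-1)$. Then
\[
\cF^Y(\tau|_{\lambda=0})=[\lambda^0]\,\cF^V(\tau)
+\bigl(\cF^D(\bt)-\cF^P(\bt)\bigr)\big|_{s=0}.
\]
\end{theorem}

{\it Remarks:}
1. The big quantum cohomology of every homogeneous space is generically
semisimple, by Li, Liu, Yu and Zhang \cite{LLYZ}. The small one need not be, and
we do not assume that it is.

2. For ample $V$ the right side of theorem \ref{main} consists of genus zero
data only. This covers all Calabi--Yau complete intersections of two or more
ample divisors, in any Picard rank. It also covers bundles such as
$\wedge^2Q(1)$ and $S^\vee(1)\oplus\cO(2)$ on $Gr(2,5)$, whose zero loci are
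among the threefolds of \cite{IIM}. For indecomposable bundles the $\Delta_k$
can differ (section \ref{examples}).

3. If $V$ is not ample, $F^P$ and $F^D$ count only curves along which $V$ has
a trivial quotient. They cannot be omitted, and we do not evaluate them in
general. Outside the Calabi--Yau case we obtain theorem \ref{general} but no
closed formula.

4. A line bundle $V$ falls under theorem \ref{main} after replacing $(X,V)$ by
$(X\times\PP^1,V\oplus\cO(2))$, which doubles $Y$. The new bundle is not ample.

\smallskip

{\it Notation:} Degrees are complex degrees. We write $H=H^*(X,\CC)$,
$N=\dim H$ and $e=e_\mu(E)$, and we use the same letter for a line bundle and
its first Chern class. The Hodge line bundle is $\EE$, and
$\lambda_1=c_1(\EE)$. The core of a genus one curve is its minimal subcurve of
genus one. With $W=H^0(X,V)^\vee$ we have $E\subset W\otimes\cO_X$ and
$P\subset X\times\PP(W)$.

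\smallskip

{\it Structure of the paper:} Section 2 collects the known results we use.
Sections 3 and 4 prove theorem \ref{general}. Section 5 compares the genus one
potentials of $P$, $E$ and $V$. Section 6 completes the proofs of theorem
\ref{main} and the corollary. Section 7 contains examples.

\section{Mirror symmetry}

\subsection{Twisted theories}\label{twisted}
For a target $Z$ and a formal input $\bt(\psi)$, put
\begin{align*}
J^Z_\bt&=1+\frac{\bt(-\hb)}{\hb}+\sum_{\beta,r}\frac{q^\beta}{r!}\,
\ev_{0*}\Bigl(\frac{\prod_{i=1}^r\ev_i^*\bt(\psi_i)}{\hb(\hb-\psi_0)}
\cap[\Mb_{0,r+1}(Z,\beta)]^\vir\Bigr),\\
\cF^Z(\bt)&=\sum_{\beta,r}\frac{q^\beta}{r!}
\int_{[\Mb_{1,r}(Z,\beta)]^\vir}\prod_{i=1}^r\ev_i^*\bt(\psi_i).
\end{align*}
The superscripts $V$ and $E$ denote twisted theories of $X$. For $V$ we insert
$e_\lambda(H^0(C,f^*V(-x_0)))$ in $J$ and $e_\lambda(R\pi_*f^*V)$ in $\cF$. For
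$E$ we insert $e_\mu(H^1(C,f^*E(-x_0)))$ and $e_\mu(R\pi_*f^*E)^{-1}$. For $E$
we use $\bar q$ in place of $q$, and for $P$ and $D$ the monomials
(\ref{sign}).

The series $J_\bt^Z$ form the {\it cone} of $Z$. For an input $\tau$ without
$\psi$, the operator $M(\tau):a\mapsto\hb\partial_aJ_\tau$ is $1+O(\hb^{-1})$.
It carries the quantum connection $\nabla_a=\hb\partial_a+a*$ to
$\hb\partial_a$. The cone consists of the $M(\tau)a$, where $a$ has no
negative powers of $\hb$ and is $1$ modulo the formal variables \cite{CG}.

Factor $e=\prod y_i$ by Chern roots and define $\Gamma$ by Stirling's series
\[
\log\Gamma=\sum_i\Bigl(\frac{y_i\log y_i-y_i}{\hb}+\frac{\log y_i}2+
\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\Bigl(\frac\hb{y_i}\Bigr)^{2k-1}\Bigr).
\]
The quantum Riemann--Roch theorem \cite{CG} says that $\Gamma$ maps the cone of
$X$ to that of $E$, and that its quantization relates the total descendant
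potentials. So for a formal parameter $\tau\in H[\mu^{\pm1}]$ there are $\tau'$
and an invertible power series $R$ in $\hb$ with
\begin{equation}\label{qrr}
\Gamma\,M^X(\tau')=M^E(\tau)\,R .
\end{equation}
The parameter $\tau'$ contains $-l(\mu\log\mu-\mu)+c_1(V)\log\mu$, which is
interpreted by the string and divisor equations.

The shift $\cS g(\mu)=e\,g(\mu-\hb)$ equals
$\Gamma\exp(-\hb\partial_\mu)\Gamma^{-1}$. Hence
\begin{equation}\label{shift}
\Sh:=(M^E)^{-1}\cS M^E=R\,\exp\bigl(-\hb\partial_\mu-(\partial_\mu\tau')*\bigr)R^{-1}.
\end{equation}
Thus $\Sh^{\pm1}$ have no poles in $\hb$ and commute with the quantum
connection. In particular $\Sh_0=\Sh|_{\hb=0}$ is a quantum multiplication.

For $\lambda=-\mu$, the Riemann--Roch operator of $V$ is $e^{-1}\Gamma$, up to
a scalar and the sign in $\bar q$. This is quantum Serre duality \cite{CG}. It
gives an invertible change of variables $\tau\mapsto\tau^V$ with
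\begin{equation}\label{serre}
M^V(\tau^V)=e^{-1}M^E(\tau)\,e ,
\end{equation}
and the operator $R$ of $V$ is a scalar multiple of $e^{-1}R$.

\subsection{Givental's formula}\label{giv}
At a semisimple point, the quantum connection has one formal solution
\[
\Phi_a=\exp(u_a/\hb)\,(\Psi_{0,a}+\hb\Psi_{1,a}+\cdots),\qquad
\Phi_a\circ\nabla=\hb\,d\circ\Phi_a ,
\]
for each idempotent $a$. The $\Psi_{i,a}$ are linear forms on the cohomology,
which we regard as the rows of a matrix $\Psi_i$. For an untwisted target we
take $\Phi_a$ homogeneous. Then
\begin{equation}\label{genusone}
d\cF=\frac12\sum_a(\Psi_1\Psi_0^{-1})_{aa}\,du_a
-\frac1{24}\sum_ad\log\Psi_{0,a}(1).
\end{equation}
This formula \cite{G1,DZ} is the genus one part of the Givental--Teleman
formula for the ancestor potential \cite{G2,Te}.

By quantum Riemann--Roch and the relation between descendants and ancestors,
the ancestor potential of $E$ at $\tau$ is obtained from that of $X$ at $\tau'$
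by the quantization of $R$. Therefore (\ref{genusone}) holds for $E$ with
$\Phi^E_a=\Phi^X_a(\tau')\circ R^{-1}$. Likewise it holds for $V$ with
$\Phi^V_a=\Phi^E_a\circ e$. By (\ref{shift}),
\begin{equation}\label{diffeq}
\Phi^E_a(\Sh b)(\mu)=\Phi^E_a(b)(\mu-\hb).
\end{equation}

\subsection{The Fourier transform}\label{fourier}
For $l\ge2$ and $g$ polynomial in $\mu$, put
\[
\widehat g=\sum_{k\ge0}\frac{s^k\,g(\xi+k\hb)}{\prod_{i=1}^ke_{\xi+i\hb}(E)} .
\]
Iritani and Koto \cite[Theorems 1.1 and 1.12, and \S4]{IK} prove the following.
There are a homogeneous map $\tau\mapsto\hat\tau\in H^*(P)[s]$ and a graded
isomorphism
\[
\Theta:H[\mu,\hb][[q,\tau]]\to H^*(P)[s,\hb][[q,\tau]],\qquad
\widehat{M^E(\tau)b}=M^P(\hat\tau)\,\Theta b .
\]
It intertwines the quantum connections in the directions of $\tau$ and $q$. It
carries $\Sh$ to $s$, and $\mu$ to
$\hb s\partial_s+(\xi+s\partial_s\hat\tau)*$.

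Now let $c_1(V)=c_1(X)$ and $\tau=0$. Since $\deg s\ge2$, the transform of
$J^E_0$ is $1+O(\hb^{-2})$. So $\hat\tau=0$ and $\Theta1=1$, and
$\Theta_0=\Theta|_{\hb=0}$ is a ring isomorphism. The terms without $s$ give
\begin{equation}\label{mods}
\Theta_0b\equiv b|_{\mu=\xi}\pmod s .
\end{equation}
By definition, $w_k$ is the determinant of $\Theta_0^{-1}$ in degree $k$. By
(\ref{mods}), $w_k=1$ for $k<l$.

The series $J^E_0(\mu-\hb)$ is homogeneous of degree $0$ and equals $I$ at
$\mu=0$. So it is $I_0+O(\hb^{-1})$. Taking polynomial parts in
$M^E\Sh1=e\,J_0^E(\mu-\hb)$, and then using (\ref{serre}), we get
\begin{equation}\label{mirror}
\Sh1=I_0\,e,\qquad J^V_{\tau^V}=I_0^{-1}J^E_0\big|_{\mu=-\lambda-\hb},
\qquad \tau^V=\gamma+\lambda\gamma_0 ,
\end{equation}
with $\gamma_0$ a scalar series. Thus $\gamma$ is the mirror transformation of
$Y$.

\subsection{The idea of the proof of theorem \ref{main}}
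We pass along the chain $Y$, $V$, $E$, $P$. The theories of $Y$ and $V$ differ
by an integral over maps whose core lifts to $P$. We enlarge the lifted part
of the curve until it is the whole curve, which gives theorem \ref{general}.

The theories of $V$, $E$ and $P$ are compared by (\ref{genusone}). The
Calabi--Yau condition says that $s\partial_s$ is a multiple of the Euler field
of $P$. For this reason the Fourier transform of the formal solutions can be
computed explicitly. The same condition forces the potential of $P$ to be
supported in $\xi$-degree $0$.

\section{Maps with fields}

In sections 3 and 4 the hypotheses are those of theorem \ref{general}.

\subsection{Reduced classes}\label{reduced}
Let $M=\Mb_{1,r}(X,\beta)$. Let $\fM$ be the smooth stack of stable weighted
$r$-marked curves of genus one, the weights being degrees for an ample class
on $X$. Suppose we are given:
\begin{itemize}
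\item a smooth stack $\fB$, proper and representable over $\fM$;
\item a curve $\tilde C$ over $\fB$, obtained from the universal curve by
inserting rational bridges at nodes;
\item a line bundle $\cL$ on $\tilde C$, with a section which induces
$R\pi_*\cO\cong R\pi_*\cL$.
\end{itemize}
A {\it field} over a point of $M\times_\fM\fB$ is an element
$p\in H^0(\tilde C,f^*E\otimes\cL)\subset W$. Nonzero fields up to scale form a
closed substack
\[
\cP(\cL)\subset(M\times_\fM\fB)\times\PP(W).
\]

A pair $(f,p)$ is a section over $\tilde C$ of the total space of
$E\otimes\cL$. Such pairs have the perfect obstruction theory $R\pi_*T$
relative to $\fB$, where $T$ is the pulled back vertical tangent bundle. The
differential of $\langle p,\sigma\rangle$ is a map $T\to\cL$. It induces a
{\it cosection}
\[
R^1\pi_*T\to R^1\pi_*\cL=\EE^\vee .
\]
This is the map of obstruction sheaves for the morphism
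$(f,p)\mapsto\langle p,\sigma\rangle$ to the total space of $\pi_*\cL$. That
space is smooth over $\fB$, so the cosection vanishes on the relative
intrinsic normal cone.

The cosection is onto where $p\neq0$. Indeed, the generator of
$H^0(\omega\otimes\cL^{-1})\cong H^0(\omega)$ and the field $p$ are generically
nonzero on the core. If the cosection vanished, Serre duality would make
$T\to\cL$ vanish on the core. But $\langle p,\sigma\rangle$ has no critical
points off the zero section, because $\sigma$ is transverse.

Replacing the obstruction sheaf by the kernel of the cosection, we obtain a
class $[\cP(\cL)]^\red$. There are two basic cases, both with $\fB=\fM$:
\[
\cP(\cO)=\Mb_{1,r}(P,\beta),\qquad \cP^\infty:=\cP(\omega\otimes\EE^{-1}).
\]
Here and below, $\beta$ is lifted to the class of $\xi$-degree $0$ on $P$.

\begin{lemma}[Boundary Lemma]\label{boundary}
For $A(\lambda)\in H^*(M)[\lambda]$,
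\begin{align*}
\int_{[\Mb_{1,r}(Y,\beta)]^\vir}A(0)={}&[\lambda^0]\int_{[M]^\vir}
A(\lambda)\,e_\lambda(R\pi_*f^*V)\\
&-(-1)^{\langle c_1(V),\beta\rangle}\int_{[\cP^\infty]^\red}A(\lambda_1-\xi).
\end{align*}
\end{lemma}

{\bf Proof.} Let $\epsilon=(-1)^{\langle c_1(V),\beta\rangle}$, and let $M^p$
be the stack of pairs $(f,p)$ with $p\in H^0(f^*E\otimes\omega)$. Its cosection
is onto outside $\Mb_{1,r}(Y,\beta)$. By the theorem of Chang and Li \cite{CL},
in the generality of \cite{CJW}, its cosection localized class \cite{KiL} is
$\epsilon[\Mb_{1,r}(Y,\beta)]^\vir$.

Compactify $M^p$ to $\PP(M^p\oplus\cO)$, with boundary $\cP^\infty$, and let
$\CC^\times$ scale $p$ with weight $-\lambda$. Choose an equivariant resolution
$K_0\to K_1$ of the obstruction theory. The cosection extends to
$K_1\to\cO(\cP^\infty)$, and is onto along the boundary. Following \cite{CJR},
we replace $K_1$ by the vector bundle
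\[
K_1'=\ker\bigl(K_1\oplus\cO\to\cO(\cP^\infty)\bigr).
\]
It contains the normal cone, it equals $K_1$ on $M^p$, and its projection to
$\cO$ is onto outside $\Mb_{1,r}(Y,\beta)$. So the virtual class defined by
$K_0\to K_1'$ is the image of $\epsilon[\Mb_{1,r}(Y,\beta)]^\vir$.

Apply virtual localization \cite{GP}. By Serre duality the zero section
contributes $\epsilon\,e_\lambda(R\pi_*f^*V)\cap[M]^\vir$. Along the boundary,
$K_1'$ is the sum of the kernel of the cosection and a trivial line of weight
$-\lambda$, and the normal bundle has class $\lambda+\xi-\lambda_1$. So the
boundary contributes
$-\lambda(\lambda+\xi-\lambda_1)^{-1}\cap[\cP^\infty]^\red$. Multiply by
$\epsilon A(\lambda)$, integrate, and take the coefficient of $\lambda^0$. \qed

\subsection{The divisor $D$}
By deformation invariance we may take $\sigma$ general.

\begin{lemma}\label{cayley}
$[\Mb_{1,r}(P,\beta)]^\red=[\Mb_{1,r}(P,\beta)]^\vir-[\Mb_{1,r}(D,\beta)]^\vir$.
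\end{lemma}

{\bf Proof.} The three classes have the same dimension. By Siebert's formula
\cite{Si}, each is the part of that dimension of $c(T^\vir)^{-1}\cap c_F$,
where $T^\vir$ is the virtual tangent bundle and $c_F$ is Fulton's canonical
class. Let $Z$ be this total class for the usual theory of $P$.

The reduced theory adds $\EE^\vee(1)-\EE^\vee$ to $T^\vir$. So its total class
is $\frac{1-\lambda_1}{1+\xi-\lambda_1}Z$. The space $\Mb_{1,r}(D,\beta)$ is the
preimage of a general hyperplane under $\Mb_{1,r}(P,\beta)\to\PP(W)$. Passing
to it multiplies $c_F$ by $\xi/(1+\xi)$ and adds $\EE^\vee(1)-\cO(1)$ to
$T^\vir$. So its total class is $\frac{\xi}{1+\xi-\lambda_1}Z$. These two
classes add up to $Z$. \qed

\section{The radial construction}

We use the radially aligned curves of Ranganathan, Santos-Parker and Wise
\cite{RSW}. Give each edge of the dual graph its smoothing parameter as
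length. Let $\rho$ be the distance from the core, taken constant on the legs.
A piecewise linear function defines a line bundle, with a canonical section if
the function is nonnegative. We use the same symbol for a function on the base
and for its divisor class. A holomorphic differential vanishes simply along
each divisor of rational tails, so
\begin{equation}\label{omega}
\omega=\EE\otimes\cO(\rho),\qquad \psi_i=\lambda_1+\rho(v_i),
\end{equation}
where $v_i$ is the vertex carrying the $i$-th marking.

Let $\fM^\rad\to\fM$ be the logarithmic modification on which the $\rho(v)$ are
totally ordered. It is proper and birational. It is smooth, since its monoids
are freely generated by the edges of the core and the gaps between consecutive
values of $\rho$ \cite[Proposition 3.3.4]{RSW}. Let $\rho_{\max}$ be the
largest value. For a series $\mathbf J(\hb)$ with coefficients in
$H^*(P)[\hb^{\pm1}]$, equal to $1$ modulo the formal variables, define
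\[
\cR(\mathbf J)=\sum_{\beta,k}\frac{\bar q^{\,\beta}}{k!}\Res_{z=0}
\int_{[\Mb_{1,k}(P,\beta)\times_\fM\fM^\rad]^\red}
\frac{\prod_{i=1}^k\ev_i^*\bigl(z\mathbf J(z)-z\bigr)}{z+\lambda_1+\rho_{\max}}\,dz .
\]

\begin{lemma}[Radial Lemma]\label{radial}
\begin{align}
\sum_{\beta,r}\frac{\bar q^{\,\beta}}{r!}\int_{[\cP^\infty]^\red}
\prod_i\ev_i^*\tau\big|_{\lambda=\lambda_1-\xi}
&=\cR\bigl(J^V_\tau|_{\lambda=-\xi-\hb}\bigr),\label{rada}\\
\sum_{\beta,r}\frac{\bar q^{\,\beta}}{r!}\int_{[\Mb_{1,r}(P,\beta)]^\red}
\prod_i\ev_i^*\bt(\psi_i)&=\cR\bigl(J^P_\bt|_{s=0}\bigr).\label{radb}
\end{align}
\end{lemma}

The proof is by localization on a master space, in the spirit of \cite{Zh}.

\subsection{The master space}
Give $\PP^1$ the logarithmic structure of the point $0$, with generator
$\delta$. Let $\fB\to\fM^\rad\times\PP^1$ be the logarithmic modification on
which $\delta$ is comparable with every $\rho(v)$. Its monoids are again free,
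so $\fB$ is smooth. The action of $\CC^\times$ on $\PP^1$, with tangent weight
$\varepsilon$ at $0$, lifts to $\fB$.

Let $\tilde C$ be obtained by subdividing the edges where $\rho=\delta$, and put
\[
\cL=\cO\bigl(\max(\rho-\delta,0)\bigr),\qquad z=-\lambda_1-\delta .
\]
In each fibre, let $C_0$ be the part where $\rho\le\delta$. The rest consists
of rational tails $(C_i,x_i)$. By (\ref{omega}) there is an exact sequence
\begin{equation}\label{seq}
0\to\cO_{C_0}\to\cL\to\bigoplus_i\omega_{C_i}(x_i)\otimes\cO(z)\to0,
\end{equation}
where $\cO(z)=\EE^{-1}(-\delta)$. The last term has no cohomology, so
$R\pi_*\cO\cong R\pi_*\cL$. By \ref{reduced}, $\cP(\cL)$ is a proper
Deligne--Mumford stack with an equivariant reduced class.

\subsection{The fixed loci}
The fibres of $\fB\to\fM^\rad$ are chains of lines, one for each value of
$\rho$. So the fixed loci in $\fB$ are of two kinds.

The first is the section over $\infty$. It is a copy of $\fM^\rad$, with normal
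weight $-\varepsilon$. On it $\delta=0$ and $\cL=\omega\otimes\EE^{-1}$.

On a locus of the second kind, $\delta$ differs from all the $\rho(v)$, and the
class $\delta$ equals $\varepsilon$. The curve consists of an inner genus one
curve, joined by bridges to $j\ge0$ tails. Let $\rho_{\max}$ refer to the inner
curve. The normal directions are the gaps below and above $\delta$. The gap
below has class
\[
\delta-\rho_{\max}=-(z+\lambda_1+\rho_{\max}).
\]
The gap above exists when $j\ge1$. Let $v_i'$ be the root of the $i$-th tail and
$T_i$ its tangent line at $x_i$. Restricting (\ref{omega}) to the node gives
$\cO(\rho(v'_i)-\delta)=T_i\otimes\cO(z)$. The gap is the minimum of the
$\rho(v_i')-\delta$, so its line bundle is a subbundle of
$\bigoplus T_i\otimes\cO(z)$.

After ordering the tails, the fixed locus therefore maps to the product of
$\fM^\rad$ for the inner curve with the bundle $\PP(\bigoplus T_i)$ over the
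moduli of the tails. This map is proper. It is birational, being an
isomorphism where the inner curve and the tails are smooth and all the
$\rho(v_i')$ are equal. If $\zeta$ is the hyperplane class, the upper gap has
class $z-\zeta$, and
\begin{equation}\label{push}
\frac1{z-\zeta}\quad\text{pushes forward to}\quad\prod_{i=1}^j\frac1{z-\psi_{x_i}} .
\end{equation}

\subsection{Proof of lemma \ref{radial}}
Integrate $\prod\ev_i^*\tau|_{\lambda=-\xi-z}$ over $[\cP(\cL)]^\red$. The
result is polynomial in $\varepsilon$, so the residues at $\varepsilon=0$ of the
fixed contributions add up to zero. The action on $M$ and $\PP(W)$ is trivial.
Hence the fixed loci are the preimages of those in $\fB$. Virtual classes are
compatible with proper birational changes of the base \cite{Ma}, so the first
kind of locus contributes minus the left side of (\ref{rada}).

On a locus of the second kind, tensor (\ref{seq}) with $f^*E$. The last term
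still has no sections, as $E\subset W\otimes\cO$. So a field vanishes on the
tails, and up to scale it is a lift of the inner map to $P$, of $\xi$-degree
$0$. The fixed part of the obstruction theory is that of the fibre product,
over copies of $X$, of the inner map (with the reduced theory) and the maps of
the tails to $X$.

The remaining part is the cohomology of the last term of the sequence, twisted
by $\cO(1)$. It is moving. By Serre duality, a tail of class $\beta_i$
contributes the factor
\[
e_{z+\xi}\bigl(H^0(C_i,f^*V(-x_i))^\vee\bigr)
=(-1)^{\langle c_1(V),\beta_i\rangle}\,e_{-\xi-z}\bigl(H^0(C_i,f^*V(-x_i))\bigr).
\]
The sign turns $\bar q^{\,\beta_i}$ into $q^{\beta_i}$. Each marking of the inner
curve is either an original marking or the point where a tail is attached. By
(\ref{push}), the sum over both possibilities inserts $zJ^V_\tau(z)-z$ at
$\lambda=-\xi-z$. Finally $d\varepsilon=-dz$, and a nilpotent shift of the
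variable does not change a residue. So these loci contribute the right side of
(\ref{rada}).

For (\ref{radb}), use the same $\fB$ with $\cL=\cO$, and insert
$\bt\bigl(\psi_i+\max(\delta-\rho(v_i),0)\bigr)$ at the $i$-th marking. This is
$\bt(\psi_i)$ over $\infty$ and on the tails. On the inner curve it is
$\bt(-z)$, by (\ref{omega}). The tails now map to $P$ with the usual obstruction
theory, and the only moving directions are those of $\fB$. The same computation
gives (\ref{radb}). \qed

\subsection{Proof of theorem \ref{general}}
By (\ref{serre}), $e\,J^V_\tau|_{\lambda=-\mu}=M^E(\tau_1)e$ for some $\tau_1$.
Applying $\cS^{-1}$ gives
\[
J^V_\tau|_{\lambda=-\mu-\hb}=M^E(\tau_1)\,\Sh^{-1}e .
\]
So this series lies on the cone of $E$. It is polynomial in $\mu$, hence equal
to $J^E_{\bt'}$ with $\bt'$ polynomial in $\mu$.

Now $P\subset X\times\PP(W)$ is the zero locus of a section of the convex bundle
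$Q(1)$, where $Q=(W\otimes\cO)/E$. In genus zero,
$H^0(f^*Q(-x_0))=H^1(f^*E(-x_0))$. By the functoriality of virtual classes
\cite{KKP},
\begin{equation}\label{restrict}
J^E_{\bt'}\big|_{\mu=\xi}=J^P_{\bt}\big|_{s=0},\qquad \bt=\bt'|_{\mu=\xi}.
\end{equation}
This $\bt$ is the one in the theorem. Hence the right sides of (\ref{rada}) and
(\ref{radb}) agree. By lemma \ref{boundary} the left side of (\ref{rada}) is
$[\lambda^0]\cF^V-\cF^Y$. By lemma \ref{cayley} the left side of (\ref{radb}) is
$(\cF^P-\cF^D)|_{s=0}$. \qed

\section{The Fourier transform in genus one}

From now on the hypotheses are those of theorem \ref{main}. Put
\[
\Delta=\Delta_0\cdots\Delta_{l-1},\qquad \alpha_k=k-\frac{n+l}2 .
\]
Since $c_1(P)=l\xi$, we have $\cF^P(0)=F^P$. By homogeneity, $\cF^E(0)$ and
$\cF^V(\tau^V)$, with $\tau^V$ as in (\ref{mirror}), do not depend on the
equivariant parameter.

\begin{lemma}[Fourier Lemma]\label{fl}
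For every integer $K>n$,
\begin{align}
F^P={}&l\,\cF^E(0)+\frac12\sum_{k=K}^{K+l-1}
\Bigl(\sum_{j<k}\log w_j+\frac{\alpha_k^2}{2l}\log\Delta\Bigr)
+\frac{n+l-2}{48}\log\Delta ,\label{PE}\\
\cF^V(\tau^V)={}&\cF^E(0)+\frac{\chi(X)}{24}\log I_0+\frac1{24}\log\Delta .\label{VE}
\end{align}
\end{lemma}

\subsection{A semisimple deformation}
To apply (\ref{genusone}), we deform to a semisimple point while keeping
homogeneity. Take a homogeneous basis $\phi_i$ of $H$ and variables $t_i$ of
degree $0$, and put
\[
\tau(t)=\sum_it_i\,\mu^{1-\deg\phi_i}\phi_i .
\]

{\it Claim:} The pair $(\hat\tau,\Theta)$ extends, with its homogeneity and its
intertwining properties, to the parameter $\tau+\tau(t)$, $\tau\in H$. The
extended $\Theta$ is an isomorphism from $H[\mu^{\pm1}]$ to $H^*(P)[s^{\pm1}]$,
both completed in $\hb,q,\tau,t$.

{\it Proof:} Modulo $(\hb,q,\tau)$ the operator $\Sh$ is multiplication by $e$,
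and inverting $e$ is the same as inverting $\mu$. So at $t=0$ we extend
$\Theta$ by inverting $\Sh$ and $s$.

We adjoin the $t_i$ one at a time. With $b=\mu^{1-\deg\phi_i}\phi_i$, we must
solve
\[
\hb\,\partial_{t_i}\Theta=\Theta\circ(b*)-(\partial_{t_i}\hat\tau*)\circ\Theta .
\]
Suppose that $(\hat\tau,\Theta)$ is known modulo $t_i^{k+1}$ and solves this
modulo $t_i^k$. The operators to be intertwined commute with $\nabla_{t_i}$ on
both sides. So the intertwining relations, which hold at $t_i=0$, hold modulo
$t_i^{k+1}$. At $\hb=0$ they say that $\Theta_0$ carries $\phi_i*$ and $\mu$ to
quantum multiplications. Hence it carries $b*$ to the multiplication by some
element, which we take as $\partial_{t_i}\hat\tau$. The right side is then
divisible by $\hb$, and determines the next coefficient of $\Theta$. \qed

\smallskip

Now set $\tau=0$. At $\mu=1$ and modulo $q$, the parameter $\tau'$ of
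(\ref{qrr}) is a translate of $\sum t_i\phi_i$ by classes of degree at least
$2$. Each $q$-coefficient of the quantum product is polynomial in such classes.
So the product of $X$ at $\tau'$ is semisimple over an algebraic closure of the
fraction field of $\CC[[q,t]]$, and the differentials of its canonical
coordinates in $t$ are independent.

Since $c_1(V)=c_1(X)$, rescaling $\mu$ moves $\tau'+l(\mu\log\mu-\mu)$ along the
Euler field of $X$. Therefore, for $b\in H[\mu^{\pm1}]$ of degree $k$,
\begin{equation}\label{phiE}
\Phi_a^E(b)=\exp\Bigl(\frac{v_a\mu-l(\mu\log\mu-\mu)}{\hb}\Bigr)\,\mu^{\alpha_k}
\Bigl(\Psi_{0,a}+\frac\hb\mu\Psi_{1,a}+\cdots\Bigr)(b|_{\mu=1}),
\end{equation}
where $v_a$ and $\Psi_i$ depend only on $(q,t)$.

\subsection{Stationary phase}
The integral $\int s^{\mu/\hb}\Phi^E_a(b)\,d\mu$ has $l$ critical points
$\mu=x$, the roots of $x^l=s\exp v_a$. Substitute $\mu=xy$ and use, with
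$\eta=\hb/lx$, the expansion at $y=1$
\[
\int\exp\Bigl(\frac{y-y\log y}{\eta}\Bigr)y^\alpha dy\sim
\sqrt{2\pi\eta}\,\exp(1/\eta)
\Bigl(1+\eta\Bigl(\frac{\alpha^2}2-\frac1{24}\Bigr)+\cdots\Bigr).
\]
Up to the factor $\sqrt{2\pi\hb/l}$, the expansion of the integral at $x$ is
\begin{equation}\label{phiP}
\exp(lx/\hb)\,x^{k-c}\Bigl(\Psi_{0,a}+\frac\hb x\Bigl(\Psi_{1,a}+
\frac{12\alpha_k^2-1}{24\,l}\Psi_{0,a}\Bigr)+\cdots\Bigr)(b|_{\mu=1}).
\end{equation}
These $lN$ linear forms carry $\mu$ to $\hb s\partial_s$ and $\nabla$ to $\hb d$.
By (\ref{diffeq}) they carry $\Sh$ to $s$. Composed with
\[
U=\Theta^{-1}=U_0+\hb U_1+\cdots,
\]
they are therefore homogeneous formal solutions for $P$ along $\hat\tau(q,t,s)$.

As $q$ and $t$ have degree $0$, the field $l\,s\partial_s$ maps to the Euler
field of $P$. The Euler multiplication thus has the $lN$ distinct eigenvalues
$lx$. So $P$ is semisimple along $\hat\tau$, and a homogeneous formal solution
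with given exponent is unique up to a constant. Hence we may use (\ref{phiP})
in (\ref{genusone}).

Let $d$ be the differential in the variables $\log q_i$, at fixed $t$, $s$ and
$\mu$. Write $\hb d+C$ for the quantum connection of $E$ in these directions.
The operator $C$ has degree $1$, and $u=U_1U_0^{-1}$ has degree $-1$. Let
$\theta_k$ be the trace of $Cu$ in degree $k$.

Rescaling basis vectors by powers of $s$ does not change $\Psi_1\Psi_0^{-1}$.
So for $P$ we may use the monomial basis of $H^*(P)[s^{\pm1}]$ in the degrees
$K\le k<K+l$. The leading matrix of (\ref{phiP}) then has blocks
$x^{k-c}\Psi_0U_0$. Summing over the $l$ roots $x$ shows that its inverse has
blocks $l^{-1}U_0^{-1}\Psi_0^{-1}x^{c-k}$. Also $d(lx)=x\,dv_a$, and
$C=\Psi_0^{-1}\mathrm{diag}(dv_a)\Psi_0$ at $\mu=1$. So the first term of
(\ref{genusone}) for $P$ is
\[
\frac12\sum_{k=K}^{K+l-1}\Bigl(\sum_a(\Psi_1\Psi_0^{-1})_{aa}dv_a+\theta_k
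+\frac{12\alpha_k^2-1}{24\,l}\sum_adv_a\Bigr).
\]
Since $\Psi_{0,a}(b)/\Psi_{0,a}(1)$ is the $a$-th eigenvalue of $b*$, the second
term is
\[
-\frac l{24}\sum_ad\log\Psi_{0,a}(1)-\frac l{24}\,d\log\det\bigl((U_01)*\bigr)
+\frac c{24}\sum_adv_a .
\]
Comparing with (\ref{genusone}) for $E$, we obtain
\begin{align}
d\cF^P-l\,d\cF^E={}&\frac12\sum_{k=K}^{K+l-1}
\Bigl(\theta_k+\frac{\alpha_k^2}{2l}\sum_adv_a\Bigr)
+\frac{n+l-2}{48}\sum_adv_a\notag\\
&-\frac l{24}\,d\log\det\bigl((U_01)*\bigr).\label{dPE}
\end{align}
Composition with the constant matrix $e$ does not change $\Psi_1\Psi_0^{-1}$.
So (\ref{genusone}) for $V$ gives
\begin{equation}\label{dVE}
d\cF^V-d\cF^E=-\frac1{24}\,d\log\det(e*).
\end{equation}

\subsection{Proof of lemma \ref{fl}}
We have $\sum dv_a=\tr C/\mu$. So every term of (\ref{dPE}) and (\ref{dVE}) has
coefficients in $\CC[[q,t]]$, and we may set $t=0$. Then $U_01=1$. The
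$\exp v_a$ are the eigenvalues of $\mu^l\Sh_0^{-1}$, which corresponds to
$(\xi*)^l/s$. Hence
\[
\det(\mu^l\Sh_0^{-1})=\Delta,\qquad \sum_adv_a=d\log\Delta .
\]

At $t=0$ the operators $C$ and $u$ preserve $H[\mu]$. Let $\theta_k$ now denote
the trace of $Cu$ on the degree $k$ part of $H[\mu]$. This changes nothing for
$k\ge n$, and $\theta_0=0$. The relation $\hb\,dU+CU=UC^P$ between the two
connections gives, at order $\hb$,
\[
dU_0\,U_0^{-1}=uC-Cu .
\]
Its trace in degree $k$ is $d\log w_k=\theta_{k+1}-\theta_k$. So
$\theta_k=\sum_{j<k}d\log w_j$. By (\ref{mirror}), $\det(e*)$ equals
$I_0^{-N}\mu^{lN}\Delta^{-1}$, and $N=\chi(X)$.

By the divisor equation, (\ref{dPE}) and (\ref{dVE}) now give (\ref{PE}) and
(\ref{VE}) for the coefficient of every $q^\beta$ with $\beta\ne0$. Both sides
vanish at $q=0$. \qed

\section{The duality}

\subsection{The determinants $w_k$}
Let $\bar w_k$ be the determinant of $U_0$ in degree $k$ of the localized rings
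$H^*(P)[s^{\pm1}]$ and $H[\mu^{\pm1}]$, at $t=0$. Note that $2c=\dim P$.

\begin{lemma}[Duality Lemma]\label{duality}
$\bar w_k=w_k/w_{2c-k}$ and $\bar w_k=\Delta_k\,\bar w_{k+1}$.
\end{lemma}

{\bf Proof.} The second identity follows from $\mu U_0=U_0\circ(\xi*)$.

An element $b$ of degree $2c\geq n$ is polynomial in $\mu$. By (\ref{mods}) and
the formula for Segre classes,
\[
\int_P\Theta_0b=\int_Pb|_{\mu=\xi}=\mu\int_Xb/e .
\]
The pairings $\int_Pbb'$ and $\mu\int_Xbb'/e$ are Frobenius forms for the quantum
products, and $U_0$ is a ring isomorphism. So $U_0$ matches these pairings
between the degrees $k$ and $2c-k$. Both are perfect on the localized rings and
independent of $q$.

On the polynomial parts of degree $k$, $U_0$ has determinant $w_k$. Their
annihilators are the degree $2c-k$ parts of $sH^*(P)[s]$ and $eH[\mu]$. On
these $U_0$ has determinant $w_{2c-k}$, because by (\ref{mods}) it induces a
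constant map $H^*(P)\to H[\mu]/(e)$. The first identity follows. \qed

\subsection{Proof of main theorem \ref{main}}
Let $h$ be the continuous function on the real line with $h(0)=0$ and with slope
$-\log\bar w_k$ on $[\alpha_k,\alpha_{k+1}]$. By lemma \ref{duality}, $h$ is
even, its slope jumps by $\log\Delta_j$ at $\alpha_{j+1}$, and for large $k$
\[
\sum_{j<k}\log w_j=2\sideset{}{'}\sum_{j\le c}\log w_j-h(\alpha_k).
\]
An even function is determined by its second derivative and its value at $0$.
Hence
\[
h(\alpha)=\sum_{j=0}^{l-1}\Bigl(\frac{\alpha^2}{2l}
-\frac l2B\Bigl(\frac{\alpha-\alpha_{j+1}}l\Bigr)
+\frac l2B\Bigl(\frac{\alpha_{j+1}}l\Bigr)\Bigr)\log\Delta_j .
\]
Substitute this in (\ref{PE}) with $K$ large, and use
$\sum_{i=0}^{l-1}B(i/l)=1/(6l)$. The terms $\alpha_k^2$ cancel, and we find
\[
\cF^E(0)=\frac{F^P}l-\sideset{}{'}\sum_{j\le c}\log w_j
+\sum_{j=0}^{l-1}\Bigl(\frac l4B\Bigl(\frac{\alpha_{j+1}}l\Bigr)
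-\frac{n+l}{48\,l}\Bigr)\log\Delta_j .
\]
Since $\alpha_{j+1}=j+1-m/2-l$, equation (\ref{VE}) becomes
\begin{equation}\label{FV}
\cF^V(\tau^V)=\frac{F^P}l+\frac{\chi(X)}{24}\log I_0
-\sideset{}{'}\sum_{j\le c}\log w_j+\sum_{j=0}^{l-1}\kappa_j\log\Delta_j .
\end{equation}

Now apply theorem \ref{general} at $\tau^V$. By (\ref{mirror}) and
(\ref{restrict}), $J^V_{\tau^V}$ at $\lambda=-\xi-\hb$ is
$I_0^{-1}J^P_0|_{s=0}$. So $\bt=(1-I_0^{-1})\psi$. The dilaton equation gives
\[
\cF^Z(\bt)|_{s=0}=F^Z+\frac{\chi(Z)}{24}\log I_0,\qquad Z=P,\,D .
\]
The fibres of $D\to X$ are $\PP^{l-1}$ over $Y$ and $\PP^{l-2}$ elsewhere, so
$\chi(D)-\chi(P)=\chi(Y)-\chi(X)$. Thus
\[
\cF^Y(\gamma)=\cF^V(\tau^V)+F^D-F^P+\frac{\chi(Y)-\chi(X)}{24}\log I_0 .
\]
By the divisor equation,
\[
\cF^Y(\gamma)=-\frac1{24}\int_Yc_{m-1}(Y)\gamma+
\sum_{\beta\neq0}N_\beta q^\beta e^{\langle\gamma,\beta\rangle}.
\]
Together with (\ref{FV}) this proves the theorem. \qed

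\subsection{Proof of the corollary}
1) If $V$ is ample, then so is $\xi$. No curve has $\xi$-degree $0$, and $P$ is
Fano, so its small quantum product is polynomial.

2) Here $c=l+1$, so the sum is $\log w_l+\frac12\log w_{l+1}$. As in lemma
\ref{duality}, $w_k$ is the determinant of $U_0:sH^*(P)[s]\to eH[\mu]$ in degree
$k$. By (\ref{mirror}) and (\ref{serre}),
\[
U_0s=I_0e,\qquad U_0(s\xi)=I_0e\mu,\qquad
U_0(sp_j)=I_0\,p_j*e=I_0e\,(p_j+q_j\partial_{q_j}\tau^V).
\]
Hence $w_l=I_0$ and
$w_{l+1}=I_0^{b_2(X)+1}\det(\delta_{ij}+q_j\partial_{q_j}\gamma_i)$.

3) By the quantum Lefschetz theorem for the inverse Euler class \cite{CCIT},
\begin{equation}\label{hyper}
\sum_\beta\bar q^{\,\beta}J^X_\beta\prod_j
\prod_{i=0}^{\langle L_j,\beta\rangle-1}(\mu-L_j-i\hb)
\end{equation}
lies on the cone of $E$. It has degree $0$, and its terms with $\beta\ne0$ are
divisible by $e$. So it is $1+O(\hb^{-2})$ and equals $J^E_0$. Setting
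$\mu=-\hb$ gives the formula for $I$.

Applying $\cS$ multiplies the $\beta$-th term of (\ref{hyper}) by
$\prod_j(\mu-L_j-\langle L_j,\beta\rangle\hb)$. This yields the relation
$(\xi-L_1)*\cdots*(\xi-L_l)=s$ on $P$. So the determinants of $(\xi-L_1)*$
between consecutive degrees are invertible polynomials in $q$, hence constant.
As this operator commutes with $\xi*$, we get $\Delta_k=\Delta_{k+1}$. In terms
of the quantum product of $E$ we also get
\begin{equation}\label{disc}
\Delta_k^{-1}=\det\bigl(1-\mu^{-1}L_1*\bigr).
\end{equation}
Finally, $\sum_{k=0}^{l-1}B((x+k)/l)=B(x)/l$. So
$\sum\kappa_k=\frac14B(m/2)-\frac m{48}$, which has the stated values. \qed

\section{Examples}\label{examples}

\subsection{Projective spaces}
Let $X=\PP^n$ and $V=\bigoplus\cO(d_j)$, with $d_j>0$ and $\sum d_j=n+1$. By the
differential equation of (\ref{hyper}), the eigenvalues of the hyperplane class
are the roots of $x^{n+1}-q\prod(d_jx-\mu)^{d_j}$. Evaluating this polynomial at
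$x=\mu/d_1$, we find from (\ref{disc}) that $\Delta_k=1-q\prod d_j^{d_j}$. For
threefolds, the terms of theorem \ref{main} after the first become
\[
\Bigl(\frac{\chi(Y)}{24}-2\Bigr)\log I_0-\frac12\log(1+q\partial_q\gamma_1)
-\frac1{12}\log\Bigl(1-q\prod d_j^{d_j}\Bigr).
\]
This is the formula of \cite{BCOV,Po}.

\subsection{An indecomposable bundle}
Let $V$ be the tangent bundle of $\PP^2$, so that $Y$ is three points. Then $P$
is the flag manifold of $\CC^3$, with quantum parameters $-qs$ and $s$. The
quantum Chevalley formula gives $\Delta_0=1-q$ and $\Delta_1=(1-q)^2$. Lemma
\ref{duality} gives $I_0=w_2=\Delta_1^{-1/2}$. Here $\kappa_0=-\frac1{24}$ and
$\kappa_1=\frac1{12}$, so the right side of theorem \ref{main} is
\[
\Bigl(-\frac3{24}-\frac1{24}+\frac2{12}\Bigr)\log(1-q)=0,
\]
as it must be. The dependence of $\kappa_k$ on $k$ is needed for this
cancellation.

\subsection{A bundle which is not ample}
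Let $X=\PP^1\times\PP^1$ and $V=\cO(2,0)\oplus\cO(0,2)$, so that $Y$ is four
points and $E=(T^*\PP^1)^2$. The hypergeometric series of $T^*\PP^1$ gives
$I_0^{-1}=(1-q_1)(1-q_2)$ and $\Delta_0=\Delta_1=I_0^{-2}$. The surface $D$
deforms to a del Pezzo surface, so $F^D=0$. Theorem \ref{main} then says that
$F^P=-\frac16\sum_i\log(1-q_i)$. This is the usual multiple cover contribution
of two rational curves in each of the two classes. In particular the last terms
of theorem \ref{main} cannot be dropped.

\end{document}
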